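\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\avg}{\frac{1}{|B|}\int_B}
\begin{document}

\title[Theta sums over convex bodies]{Sharp almost sure bounds for theta sums over convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1977 Fiedler, Jurkat and K\"orner determined the exact growth of almost every quadratic exponential sum in one variable. In several variables, bounds of the same strength were known for smooth cutoffs, whereas for a cube they lost a power of the logarithm. We determine the exact growth in every dimension $n$ and for every convex body. For almost every quadratic form, the sum over the $M$-th dilate of the body is $O(M^{n/2}\psi(\log M))$, uniformly in the linear term, if and only if $\sum_j\psi(j)^{-2n-2}<\infty$. The main step is a sharp weak-type maximal estimate. We regard the sum as a matrix coefficient of the metaplectic representation and control the boundary of the body by a Strichartz estimate, which combines covariance with linear and bilinear decoupling.
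\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The size of exponential sums with a quadratic phase is an old question in number theory and harmonic analysis, going back to Hardy and Littlewood \cite{HL}. In one variable the typical size is known exactly. Let $\psi:[0,\infty)\to[1,\infty)$ be nondecreasing. Fiedler, Jurkat and K\"orner \cite{FJK} proved that
\[
\sup_{y}\Big|\sum_{1\leq m\leq M}e\big(\tfrac12 Xm^2+ym\big)\Big|=O_X\big(M^{1/2}\psi(\log M)\big)
\]
for almost every $X\in\R$ if and only if $\sum_j\psi(j)^{-4}<\infty$. Here $e(s)=\exp(2\pi i s)$.

We solve the same problem in $n\geq2$ variables. Let $\Sym_n$ be the space of real symmetric $n\times n$ matrices. For a function $a$ summable on $\Z^n$, set
\[
\theta_a(X,y)=\sum_{m\in\Z^n}a(m)\,e\big(\tfrac12Xm\cdot m+y\cdot m\big),\qquad
\theta^*_a(X)=\sup_{y\in\R^n}|\theta_a(X,y)|.
\]
We write $\theta^*_E$ when $a$ is the indicator function of a set $E$. The function $\theta_a^*$ has period $1$ in each entry of $X\in\Sym_n$, so we consider it on the cube $\T\subset\Sym_n$ of matrices with entries in $[0,1]$.

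Our starting point is the work of Cauli, Nicola and Tabacco \cite{CNT}. They use the symplectic covariance of the Wigner distribution to bound matrix coefficients of the metaplectic representation, uniformly for vectors in the modulation space $M^1$. Integration against Haar measure then gives a sharp weak-type estimate, and Strichartz estimates for rougher data follow. A theta sum is also such a matrix coefficient, with the Dirac comb as one of the two vectors, and we follow the same scheme. The difficulty is that an indicator function does not belong to $M^1$.

Throughout, $\Omega\subset\R^n$ is a convex body, that is, a compact convex set with nonempty interior. No smoothness or curvature is assumed.

\begin{theorem}[Weak-type maximal estimate]\label{thm1}
For every $M\geq1$,
\[
\Big\|\sup_{0<t\leq M}\theta^*_{t\Omega}\Big\|_{L^{2n+2,\infty}(\T)}\lesssim M^{n/2}.
\]
\end{theorem}

Neither exponent can be improved (see Section \ref{sec4}). For boxes the estimate is automatically uniform in the position and the side lengths.

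\begin{corollary}[Uniform estimate for boxes]\label{cor2}
Let $\mathcal R_M$ be the family of all boxes in $\R^n$ with sides parallel to the axes and of length at most $M$. For every $M\geq 1$,
\[
\Big\|\sup_{R\in\mathcal R_M}\theta^*_R\Big\|_{L^{2n+2,\infty}(\T)}\lesssim M^{n/2}.
\]
\end{corollary}

Our main result is the following zero--one law.

\begin{theorem}[Almost sure growth]\label{thm3}
Let $\psi:[0,\infty)\to[1,\infty)$ be nondecreasing. For almost every $X\in\Sym_n$,
\[
\limsup_{M\to\infty}\frac{\theta^*_{M\Omega}(X)}{M^{n/2}\,\psi(\log M)}=
\begin{cases}
0&\text{if }\sum_j\psi(j)^{-2n-2}<\infty,\\
\infty&\text{if }\sum_j\psi(j)^{-2n-2}=\infty.
\end{cases}
\]
The same holds with $\sup_{R\in\mathcal R_M}\theta^*_R$ in place of $\theta^*_{M\Omega}$.
\end{theorem}

In particular the sums are $O(M^{n/2}(\log M)^{\frac1{2n+2}+\epsilon})$ almost surely, and this is false for $\epsilon=0$.

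For the cube, Cosentino and Flaminio \cite{CF} proved this bound with an additional factor $(\log M)^n$. Marklof and Welsh \cite{MW1} proved the convergence half of Theorem \ref{thm3} for Schwartz cutoffs, and the bound $O(M^{n/2+\epsilon})$ for boxes. The variant in which $y$ is generic as well is treated in \cite{MW2}, and limit distributions are studied in \cite{GMO}. For a general convex body we are not aware of an earlier bound even of order $M^{n/2+\epsilon}$.

The estimates for smooth cutoffs that we use are essentially those of \cite{MW1}. The new ingredient is a local Strichartz estimate for thin layers along $\partial\Omega$ (Proposition \ref{layer}). For a layer of relative thickness $\delta$, covariance reduces the supremum over $y$ to about $\delta^{-n}$ values, however large $M$ is. The required moments are then obtained from the decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ}.

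Section \ref{sec2} collects the facts we need on lattices, time-frequency analysis, decoupling and convex bodies. The proofs of the results above are in Section \ref{sec3}. Section \ref{sec4} comments on the method and on sharpness.

\section{Preliminaries}\label{sec2}

\subsection{Notation}
We set
\[
d=n-1,\qquad p=2n+2.
\]
Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $n$, $\Omega$, $\epsilon$ and fixed cutoff functions. The space $L^{p,\infty}$ has the quasi-norm $\sup_{\lambda>0}\lambda|\{|F|>\lambda\}|^{1/p}$, which is equivalent to a norm. A change of summation index and Fourier inversion give, respectively,
\begin{align}
|\theta_a(X,y)|&=|\theta_{a(\cdot+k)}(X,y+Xk)|,\qquad k\in\Z^n,\label{shift}\\
\theta^*_{\chi a}(X)&\leq\|\widehat\chi\|_{L^1}\,\theta_a^*(X),\qquad \chi\in\mathcal S(\R^n).\label{mult}
\end{align}

\subsection{Symplectic lattices}
Let $G=Sp(n,\R)$ and $\Gamma=Sp(n,\Z)$. We identify $G/\Gamma$ with the set of lattices $S\Z^{2n}$, $S\in G$, and denote its invariant probability measure by $\mu$. The \emph{height} of such a lattice is
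\[
\alpha(\Lambda)=\sum_{z\in\Lambda}e^{-\pi|z|^2}\geq 1.
\]
Poisson summation gives
\begin{equation}\label{poisson}
\sum_{z\in\Lambda}e^{-\pi|z-z_0|^2/s^2}\leq s^{2n}\alpha(\Lambda),\qquad s\geq1,\ z_0\in\R^{2n}.
\end{equation}
Hence a unit ball contains $O(\alpha(\Lambda))$ points of $\Lambda$. Using also $\|S^{-1}\|=\|S\|$ for $S\in G$, we get
\begin{equation}\label{height}
\sum_{z\in\Lambda}(1+|z-z_0|)^{-2n-1}\lesssim\alpha(\Lambda),\qquad
\alpha(S\Lambda)\leq\|S\|^{2n}\alpha(\Lambda).
\end{equation}
Conversely, a ball of radius $\epsilon/2$ contains at most as many lattice points as the ball of radius $\epsilon$ about the origin. Therefore
\begin{equation}\label{count}
\alpha(\Lambda)\lesssim_\epsilon\#\{z\in\Lambda:|z|\leq\epsilon\}.
\end{equation}

For $H\geq1$ and $X\in\Sym_n$ put
\[
D_H=\begin{pmatrix}H^{-1}I&0\\0&HI\end{pmatrix},\quad
U_X=\begin{pmatrix}I&0\\-X&I\end{pmatrix},\quad
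\alpha_H(X)=\alpha(D_HU_X\Z^{2n}).
\]
Since $D_HU_XD_H^{-1}=U_{H^2X}$, \eqref{height} implies
\begin{equation}\label{temp}
\alpha_H(X)\leq(1+H^2\|X-X_0\|)^{2n}\,\alpha_H(X_0).
\end{equation}

We will use the following case of the Borel--Cantelli theorem of Kleinbock and Margulis \cite[Theorem 1.7]{KM}. Let $\Delta$ be uniformly continuous on $G/\Gamma$, with $\mu\{\Delta\geq s\}\asymp e^{-cs}$ for $s\geq0$ and some $c>0$. If $\sum_j\mu\{\Delta\geq s_j\}=\infty$, then almost every $\Lambda$ satisfies $\Delta(D_{e^j}\Lambda)\geq s_j$ for infinitely many $j$.

\begin{proposition}\label{volume}
Uniformly for $H\geq1$ and $V>0$,
\begin{equation}\label{tail}
|\{X\in\T:\alpha_H(X)\geq V\}|\lesssim V^{-p/2}.
\end{equation}
If $\sum_j\psi(j)^{-p}=\infty$, then $\limsup_j\alpha_{e^j}(X)/\psi(j)^2=\infty$ for almost every $X\in\T$.
\end{proposition}

\begin{proof}
We first show (cf.\ \cite{MW1}) that
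\begin{equation}\label{haar}
\mu\{\alpha\geq V\}\asymp V^{-n-1},\qquad V\geq1.
\end{equation}
By reduction theory \cite{Borel}, a Siegel set covers $G/\Gamma$ with bounded multiplicity. Its elements have Iwasawa decomposition $ka_tu$, with $a_t=\operatorname{diag}(e^{-t_1},\dots,e^{-t_n},e^{t_1},\dots,e^{t_n})$. Here $u$ and $a_tua_t^{-1}$ are bounded, and the variables $s_j=j(t_j-t_{j+1})$, where $t_{n+1}=0$, are bounded below. By \eqref{height}, the height is comparable to
\[
\alpha(a_t\Z^{2n})\asymp e^{t_1+\dots+t_n}=e^{s_1+\dots+s_n}.
\]
The density of Haar measure is
\[
\exp\Big(-2\sum_j(n+1-j)t_j\Big)=\exp\Big(-\sum_j(2n+1-j)s_j\Big).
\]
Integrating first in $s_n$ gives at most $CV^{-n-1}\exp(-\sum_{j<n}(n-j)s_j)$, which is integrable in the other variables. Restricting those variables to $[0,1]$ gives the lower bound in \eqref{haar}.

Let $\mathcal P$ be a compact neighbourhood of the identity in the group of block upper triangular symplectic matrices. The matrices $D_HSD_H^{-1}$ are bounded for $S\in\mathcal P$ and $H\geq1$, so
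\[
\alpha(D_HSU_X\Z^{2n})\asymp\alpha_H(X).
\]
The product $(S,X)\mapsto SU_X$ is a coordinate system on an open subset of $G$. By compactness, the image in $G/\Gamma$ of the product measure on $\mathcal P\times\T$ is at most $C\mu$. Since $D_H$ preserves $\mu$, \eqref{tail} follows from \eqref{haar}.

Finally, $\log\alpha$ is uniformly continuous by \eqref{height}. Apply the theorem of Kleinbock and Margulis to the levels $\log(L\psi(j)^2)$, for $L=1,2,\dots$. It shows that $\limsup_j\alpha(D_{e^j}\Lambda)/\psi(j)^2=\infty$ for almost every $\Lambda$. Fubini's theorem on $\mathcal P\times\T$ gives the last assertion.
\end{proof}

\subsection{The space $M^1$ and the ambiguity function}
Let $\varphi(x)=e^{-\pi|x|^2}$ and $\varphi_z=e(\omega\,\cdot)\varphi(\cdot-x)$ for $z=(x,\omega)\in\R^{2n}$. The norm
\[
\|f\|_{M^1}=\int_{\R^{2n}}|\langle f,\varphi_z\rangle|\,dz
\]
is translation invariant and bounded on bounded subsets of $\mathcal S(\R^n)$. Moreover $f=2^{n/2}\int\langle f,\varphi_z\rangle\varphi_z\,dz$; see \cite{Gr}. The ambiguity function, which is the symplectic Fourier transform of the Wigner distribution, is
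\[
Af(x,\omega)=\int_{\R^n}f\big(\xi+\tfrac x2\big)\overline{f\big(\xi-\tfrac x2\big)}\,e(-\omega\cdot\xi)\,d\xi.
\]
Let $f\in\mathcal S(\R^n)$. Expand $|\theta_{f(\cdot/H)}|^2$ as a sum over pairs $(m+k,m)$ and apply Poisson summation in $m$. This gives
\begin{equation}\label{cov}
|\theta_{f(\cdot/H)}(X,y)|^2=H^n\sum_{k,l\in\Z^n}(-1)^{k\cdot l}e(k\cdot y)\,Af\big(D_HU_X(k,l)\big).
\end{equation}
This is symplectic covariance: the dilation and the quadratic phase act on $Af$ through the matrix $D_HU_X$.

\begin{proposition}\label{point}
For $f\in\mathcal S(\R^n)$, $H\geq1$ and $X\in\Sym_n$,
\begin{equation}\label{upper}
\theta^*_{f(\cdot/H)}(X)\lesssim H^{n/2}\alpha_H(X)^{1/2}\|f\|_{M^1}.
\end{equation}
If $H$ is large enough in terms of $\Omega$, then for every $X$
\begin{equation}\label{lower}
\theta^*_{H\Omega}(X)\gtrsim H^{n/2}\alpha_H(X)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
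We have $|A\varphi_z(\zeta)|=2^{-n/2}e^{-\pi|\zeta|^2/2}$. Thus \eqref{cov} and \eqref{poisson} give \eqref{upper} for $f=\varphi_z$. The general case follows by integration in $z$.

For \eqref{lower}, fix a nonzero smooth $f$ with compact support in the interior of $\Omega$. Let $a_x=f((\cdot-x)/H)$ for $x\in[0,1]^n$. By \eqref{cov},
\begin{align*}
F(x,y)&:=|\theta_{a_x}(X,y-Xx)|^2\\
&=H^n\sum_{k,l}(-1)^{k\cdot l}e(k\cdot y-l\cdot x)\,Af\big(D_HU_X(k,l)\big).
\end{align*}
Integrating over $[0,1]^{2n}$ gives $\int F=H^n\|f\|_2^2$. Since $Af(0)\neq0$, Parseval's identity and \eqref{count} give $\int F^2\gtrsim H^{2n}\alpha_H(X)$. Hence $\sup F\gtrsim H^n\alpha_H(X)$. For large $H$ we have $a_x=a_x\mathbf 1_{H\Omega}$, so $\theta^*_{a_x}\leq\|\widehat f\|_1\theta^*_{H\Omega}$ by \eqref{mult}.
\end{proof}

\subsection{Decoupling}
Consider the graph over $[0,1]^N$ of a basis of a space $\mathcal Q$ of quadratic forms on $\R^N$. Divide $[0,1]^N$ into cubes $\tau$ of side $\rho$. Let $F_\tau$ have Fourier support in the $\rho^2$-neighbourhood of the part of the graph above $\tau$. The $\ell^qL^q$ case of the main theorem of \cite{GOZZ} states that, for $2\leq q<\infty$,
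\[
\Big\|\sum_\tau F_\tau\Big\|_q\lesssim\rho^{-g-\epsilon}\Big(\sum_\tau\|F_\tau\|_q^q\Big)^{1/q},
\]
where
\begin{equation}\label{gozz}
g=\max\Big[(\dim E+\dim E_0)\Big(\frac12-\frac1q\Big)-\frac{2\operatorname{codim}\mathcal V}{q}\Big].
\end{equation}
The maximum is over subspaces $E_0\subset E\subset\R^N$ and $\mathcal V\subset\mathcal Q$ such that the bilinear form of each element of $\mathcal V$ vanishes on $E_0\times E$. (In \cite{GOZZ} this is expressed through the least number of variables, $\dim E-\dim E_0$, on which the forms in $\mathcal V$ depend after restriction to $E$.)

We need two instances. For $\kappa=1,2$ let
\[
\Phi_\kappa(u_1,\dots,u_\kappa)=\Big(u_1,\dots,u_\kappa,\sum_iu_i\otimes u_i\Big)\in\R^{\kappa d}\times\Sym_d.
\]
The case $\kappa=1$ below is the quadratic case of \cite{GZ}.

\begin{proposition}\label{dec}
Let $q=2+2n/\kappa$ and $0<\rho\leq1$. Let $F_\iota$ be finitely many Schwartz functions on a Euclidean space, and let $T$ be an affine map of the frequency space onto $\R^{\kappa d}\times\Sym_d$. Suppose that $T(\operatorname{supp}\widehat{F_\iota})$ lies within $C\rho^2$ of $\Phi_\kappa(\{|u-z_\iota|\leq C\rho\})$, where $|z_\iota|\leq C$. Suppose also that each ball of radius $\rho$ contains $z_\iota$ for at most $K$ indices. Then, with a constant independent of $T$,
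\[
\Big\|\sum_\iota F_\iota\Big\|_q^q\lesssim K^q\rho^{-\kappa d(q/2-1)-\epsilon}\sum_\iota\|F_\iota\|_q^q.
\]
\end{proposition}

\begin{proof}
After a modulation and a linear change of variables, $T$ is a coordinate projection. The remaining variables can then be frozen, by Fubini's theorem. Using finitely many translated grids, we group the indices into cubes of side $C'\rho$, with $O(K)$ indices in each cube. It therefore suffices to show that $g\leq\kappa d(\frac12-\frac1q)$ in \eqref{gozz}. For our value of $q$ this means
\begin{equation}\label{lin}
\frac n2(\dim E_0-\operatorname{codim}E)\leq\kappa\operatorname{codim}\mathcal V.
\end{equation}

Identify $\mathcal Q$ with $\Sym_d$. Choose a Hilbert--Schmidt orthonormal basis $(Q_i)$ which extends a basis of $\mathcal V$. The sum $\sum Q_i^2$ does not depend on the orthonormal basis, and equals $\frac{d+1}2I=\frac n2I$. Let $\widetilde Q_i$ be the direct sum of $\kappa$ copies of $Q_i$. In terms of orthogonal projections,
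\[
\|P_E\widetilde Q_iP_{E_0}\|_{HS}^2\geq\|\widetilde Q_iP_{E_0}\|_{HS}^2-\|P_{E^\perp}\widetilde Q_i\|_{HS}^2.
\]
The left side vanishes if $Q_i\in\mathcal V$ and is at most $\kappa$ otherwise. Summing over $i$ gives \eqref{lin}.
\end{proof}

\subsection{Convex bodies}
The boundary $\partial\Omega$ is a finite union of Lipschitz graphs. We call $b\in\partial\Omega$ \emph{$r$-regular} if it belongs to a closed ball of radius $r$ contained in $\Omega$. Such a point has a unique outer unit normal $\nu_b$. The first assertion below goes back to McMullen \cite{McM}.

\begin{proposition}\label{convex}
The boundary points which are not $r$-regular have surface measure $O(r)$. If $b$ and $b'$ are $r$-regular, then
\begin{gather}
\frac r2|\nu_b-\nu_{b'}|^2\leq\nu_b\cdot(b-b')\leq\frac1{2r}|b-b'|^2,\label{g1}\\
\nu_b\cdot(b-b')\lesssim|\nu_b-\nu_{b'}|.\label{g2}
\end{gather}
\end{proposition}

\begin{proof}
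After a translation, $\Omega$ contains the ball of radius $r_0$ about the origin, and we may assume $r<r_0$. The centres of the balls of radius $r$ contained in $\Omega$ form a convex body $\Omega_r\supset(1-r/r_0)\Omega$. Each point of $\partial\Omega_r$ is the nearest point of $\Omega_r$ to some $r$-regular point. The nearest point map is $1$-Lipschitz, so the regular points have measure at least
\[
|\partial\Omega_r|\geq(1-r/r_0)^{d}|\partial\Omega|.
\]

The first inequality in \eqref{g1} holds because $b'-r\nu_{b'}+r\nu_b$ belongs to $\Omega$, and hence lies below the supporting hyperplane at $b$. The second is a restatement of $|b'-b+r\nu_b|\geq r$. Finally, $\nu_b\cdot(b-b')\leq(\nu_b-\nu_{b'})\cdot(b-b')$ gives \eqref{g2}.
\end{proof}

\section{Proof of the main results}\label{sec3}

We begin with three propositions on sums near the boundary. Let $1\leq H\leq M$ and $\delta=H/M$. For a large fixed constant $C_0$, set
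\[
\mathcal J=\{j\in\Z^n:\operatorname{dist}(\delta j,\partial\Omega)\leq C_0\delta\}.
\]
For $J\subset\mathcal J$ let $\beta(J)=\delta^d\#J$, so that $\beta(J)\lesssim1$. A \emph{layer on $J$} is a function
\[
a=\sum_{j\in J}a^j,\qquad a^j(x)=f_j(x/H-j),
\]
where the $f_j$ belong to a bounded subset of $C_c^\infty(\R^n)$. Constants may depend on that subset.

We fix a cube $B\subset\Sym_n$ of side $H^{-2}$ and centre $X_0$, and write
\[
\alpha_0=\alpha_H(X_0),\qquad\mathcal A=(M^n\alpha_0)^{1/2}.
\]
By \eqref{temp}, $\alpha_H\asymp\alpha_0$ on $B$.

The first proposition improves Bernstein's inequality in $y$ by the factor $H^{-n}\alpha_H(X)$.

\begin{proposition}\label{bern}
Let $\kappa\in\{1,2\}$ and $q\geq1$. Let $a_1,\dots,a_\kappa$ be layers supported in a rectangular box $\Pi$, of any orientation, with all sides at least $H$. Then
\[
\sup_y\prod_i|\theta_{a_i}(X,y)|^q\lesssim\frac{|\Pi|}{H^n}\,\alpha_H(X)\int_{[0,1]^n}\prod_i\sup_{s\in[0,H]^n}|\theta_{a_i(\cdot+s)}(X,y)|^q\,dy.
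\]
\end{proposition}

\begin{proof}
For $k\in\Z^n\cap[0,H]^n$ let $\Theta_k(y)=\prod_i\theta_{a_i(\cdot+k)}(X,y)$. The frequencies of all these trigonometric polynomials lie in one box with sides comparable to those of $\Pi$. Hence $\Theta_k=\Theta_k*h$ for a function $h$ on $\R^n$ with
\[
\|h\|_1\lesssim1,\qquad|h(y)|\lesssim|\Pi|(1+H|y|)^{-2n-1}.
\]
By \eqref{shift} and H\"older's inequality,
\begin{align*}
|\Theta_0(y_0)|^q&=|\Theta_k(y_0+Xk)|^q\\
&\lesssim\int_{[0,1]^n}|\Theta_k(y)|^q\sum_{l\in\Z^n}|h(y_0-y+Xk-l)|\,dy.
\end{align*}
Now average over $k$, which takes at least $H^n$ values. By \eqref{height} with $z_0=(0,H(y_0-y))$, the sum of $|h(y_0-y+Xk-l)|$ over $k$ and $l$ is $O(|\Pi|\alpha_H(X))$.
\end{proof}

The supremum over $s$ costs only a constant. Indeed, the fundamental theorem of calculus in each variable gives
\begin{equation}\label{sob}
\sup_{s\in[0,H]^n}|\theta_{a(\cdot+s)}|^q\lesssim\sum_{\mathbf e\in\{0,1\}^n}H^{-n}\int_{[0,H]^n}|\theta_{(H\partial)^{\mathbf e}a(\cdot+s)}|^q\,ds,
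\end{equation}
and each $(H\partial)^{\mathbf e}a(\cdot+s)$ is, uniformly, a layer on the same set as $a$.

Let $r=\delta^\gamma$, where $\gamma>0$ is a small constant depending only on $n$. We call $j\in\mathcal J$ \emph{regular} if there is an $r$-regular point $b_j$ within $(C_0+1)\delta$ of $\delta j$, and we fix such a point. Otherwise $j$ is \emph{singular}, and $b_j$ denotes any boundary point within $C_0\delta$ of $\delta j$.

For singular $j$, the boundary points within $\delta$ of $b_j$ are not $r$-regular. These sets have measure $\gtrsim\delta^d$ and bounded overlap. By Proposition \ref{convex}, the set $\mathcal J_0$ of singular indices satisfies
\begin{equation}\label{sing}
\beta(\mathcal J_0)\lesssim r.
\end{equation}

In part (ii) of the next proposition we decouple a product along the sum of the two frequency surfaces, an idea of Bourgain \cite{Bo}. We approach the finest scale in several steps, as in \cite{PS}.

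\begin{proposition}\label{moments}
Suppose that $\gamma$, and then $\delta$, are small enough.

{\rm(i)} If $a$ is a layer on $J$, supported in a box $\Pi$ with all sides at least $H$, then
\[
\avg(\theta_a^*)^p\,dX\lesssim\delta^{1-\epsilon}\,\frac{|\Pi|}{M^n}\,\beta(J)\,\mathcal A^p.
\]

{\rm(ii)} Let $a_1,a_2$ be layers on sets $J_1,J_2$ of regular indices, and suppose that $|\nu_{b_j}-\nu_{b_{j'}}|\geq r$ for all $j\in J_1$, $j'\in J_2$. Then
\[
\avg\sup_y|\theta_{a_1}\theta_{a_2}|^{n+2}\,dX\lesssim\delta^{7/4}\beta(J_1)\beta(J_2)\,\mathcal A^{2n+4}.
\]
\end{proposition}

\begin{proof}
In case (i) take $\kappa=1$, $q=p$, $a_1=a$, $J_1=J$. In case (ii) take $\kappa=2$, $q=n+2$. In both cases $q=2+2n/\kappa$.

Fix a Schwartz function $\eta$ on $\Sym_n\times\R^n$ with compactly supported Fourier transform, such that $|\eta|\geq1$ when all coordinates lie in $[-1,1]$. For $\mathbf j\in\prod_iJ_i$ set
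\[
F_{\mathbf j}(X,y)=\eta\big(H^2(X-X_0),y/M\big)\prod_{i=1}^\kappa\theta_{a_i^{j_i}}(X,y),\qquad F=\sum_{\mathbf j}F_{\mathbf j}.
\]
By periodicity in $y$,
\begin{equation}\label{Fbig}
\avg\int_{[0,1]^n}\prod_i|\theta_{a_i}|^q\,dy\,dX\lesssim\frac{\|F\|_q^q}{|B|M^n}.
\end{equation}
For a single term of a layer, Parseval's identity and \eqref{upper} give
\[
\int_{[0,1]^n}|\theta_{a^j}|^{\kappa q}\,dy\lesssim H^n(\theta^*_{a^j})^{\kappa q-2}\lesssim H^{n\kappa q/2}\alpha_H(X)^{\kappa q/2-1}.
\]
By H\"older's inequality, \eqref{temp} and the decay of $\eta$, it follows that
\begin{equation}\label{Fsmall}
\frac{\|F_{\mathbf j}\|_q^q}{|B|M^n}\lesssim\delta^{n\kappa q/2}\,\alpha_0^{-1}\mathcal A^{\kappa q}.
\end{equation}

We label by $(\zeta,Z)\in\R^n\times\Sym_n$ the frequency of the character $e(M\zeta\cdot y+\frac12M^2\operatorname{tr}(ZX))$. Then every frequency of $F_{\mathbf j}$ has the form
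\begin{equation}\label{freq}
(\zeta,Z)=\Big(\sum_i\xi_i,\ \sum_i\xi_i\otimes\xi_i\Big)+O(\delta^2),\qquad\xi_i=b_{j_i}+O(\delta).
\end{equation}
We claim that
\begin{equation}\label{claim}
\|F\|_q^q\lesssim\delta^{-\kappa d(q/2-1)-\epsilon_\kappa}\sum_{\mathbf j}\|F_{\mathbf j}\|_q^q,\qquad\epsilon_1=\epsilon,\quad\epsilon_2=\tfrac14.
\end{equation}
Assume this for the moment. By \eqref{Fsmall}, the left side of \eqref{Fbig} is then at most a constant times
\[
\delta^{\kappa q/2-\epsilon_\kappa}\,\alpha_0^{-1}\mathcal A^{\kappa q}\prod_i\beta(J_i).
\]
This holds for all layers on the sets $J_i$. By Proposition \ref{bern} and \eqref{sob}, we may replace the integral in $y$ by a supremum at the cost of a factor $\delta^{-n}\alpha_0|\Pi|/M^n$. In case (ii) we take for $\Pi$ a cube of side $O(M)$. Since $\kappa q/2-n=\kappa$, both assertions follow.

For $\kappa=1$, split $J$ into boundedly many parts, so that in each part the points $b_j$ lie on one Lipschitz graph. Let $P$ be the orthogonal projection onto the base of that graph. Proposition \ref{dec} gives \eqref{claim}, with $T(\zeta,Z)=(P\zeta,PZP)$, $z_j=Pb_j$, $\rho=\delta$ and $K=O(1)$.

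Now let $\kappa=2$. Fix $L$ with $2nq(2/3)^L\leq1/12$, and require
\[
5\gamma\leq(2/3)^L,\qquad9nqL\gamma\leq1/12.
\]
For $0\leq i\leq L$, let $\sigma_i$ be the largest power of $2$ not exceeding $\delta^{(2/3)^i}$. Then $\sigma_0\asymp\delta$, $\sigma_{i-1}\asymp\sigma_i^{3/2}$ and $\sigma_L\leq r^5$. For a dyadic cube $\tau\subset\R^{2n}$, let $F_\tau$ be the sum of the $F_{\mathbf j}$ with $(b_{j_1},b_{j_2})\in\tau$. Let $\Sigma_i=\sum\|F_\tau\|_q^q$, the sum being over the cubes of side $\sigma_i$. H\"older's inequality gives
\[
\|F\|_q^q\lesssim\sigma_L^{-2nq}\Sigma_L\lesssim\delta^{-1/12}\Sigma_L,\qquad\Sigma_0\lesssim\sum_{\mathbf j}\|F_{\mathbf j}\|_q^q.
\]
Thus \eqref{claim} follows by iteration once we prove
\begin{equation}\label{step}
\Sigma_i\lesssim r^{-9nq}(\sigma_i/\sigma_{i-1})^{2d(q/2-1)+1/12}\,\Sigma_{i-1},\qquad1\leq i\leq L.
\end{equation}

Fix a cube $\tau$ of side $\sigma=\sigma_i$ containing a pair $(b,b')=(b_{j_1},b_{j_2})$. Write $b-b'=\ell\vartheta$ with $\ell>0$ and $|\vartheta|=1$. Let $P$ be the orthogonal projection onto $\vartheta^\perp\simeq\R^d$. The separation of the normals and \eqref{g1} give
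\[
\ell\gtrsim r^3,\qquad|\nu_b\cdot\vartheta|\gtrsim r^3,\qquad|\nu_{b'}\cdot\vartheta|\gtrsim r^3.
\]
Let $c,c'$ be $r$-regular points within $O(\sigma)$ of $b$. By \eqref{g1}, $|\nu_b-\nu_c|\lesssim\sigma/r$ and $|\nu_c\cdot(c-c')|\lesssim(\sigma/r)|c-c'|$. Hence $|\nu_b\cdot(c-c')|\lesssim(\sigma/r)|c-c'|$. Solving for the component of $c-c'$ along $\vartheta$, we find
\[
|c-c'|\lesssim r^{-3}|P(c-c')|+\sigma r^{-4}|c-c'|.
\]
Since $\sigma\leq r^5$ and $r$ is small, this yields
\begin{equation}\label{bilip}
|c-c'|\lesssim r^{-3}|P(c-c')|.
\end{equation}
The same inequality holds near $b'$.

We next describe the frequencies of $F_\tau$. The affine map
\[
(\zeta,Z)\mapsto(\zeta',Z')=(\zeta-2b',\ Z-\zeta\otimes b'-b'\otimes\zeta+2b'\otimes b')
\]
replaces $\xi_i$ by $\xi_i-b'$ in \eqref{freq}. Write
\[
\xi_1-b'=u+(\ell+s)\vartheta,\qquad\xi_2-b'=v+s'\vartheta,
\]
where $u,v\perp\vartheta$. All of $u,v,s,s'$ are $O(\sigma)$. Up to errors $O(\delta^2)$,
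\[
P\zeta'=u+v,\qquad PZ'\vartheta=\ell u+su+s'v,\qquad PZ'P=u\otimes u+v\otimes v.
\]
Consider the surjective affine map
\[
T(\zeta,Z)=\Big(\frac{PZ'\vartheta}{\ell\sigma},\ \frac{P\zeta'}{\sigma}-\frac{PZ'\vartheta}{\ell\sigma},\ \frac{PZ'P}{\sigma^2}\Big).
\]
Because $\delta^2\lesssim\sigma^3$, it satisfies
\[
T(\zeta,Z)=\Phi_2(u/\sigma,v/\sigma)+O(\rho^2),\qquad\rho=(\sigma r^{-3})^{1/2}\leq1.
\]

Consider the subcubes $\tau'\subset\tau$ of side $\sigma_{i-1}$ which contain one of the pairs $(b_{j_1},b_{j_2})$. In each of them choose such a pair $(c_1,c_2)$, and put
\[
z_{\tau'}=\sigma^{-1}\big(P(c_1-b'),P(c_2-b')\big).
\]
For the frequencies of $F_{\tau'}$, the point $(u,v)/\sigma$ is within $O(\sigma^{1/2})=O(\rho)$ of $z_{\tau'}$. If several points $z_{\tau'}$ lie in a ball of radius $\rho$, then \eqref{bilip} places the corresponding pairs in a ball of radius $O(r^{-9/2}\sigma^{3/2})$ in $\R^{2n}$. There are thus $O(r^{-9n})$ such subcubes. Apply Proposition \ref{dec} with $K=O(r^{-9n})$, note that $\rho^{-1}\lesssim\sigma_i/\sigma_{i-1}$, and sum over $\tau$. This proves \eqref{step}.
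\end{proof}

We combine the two estimates by a broad--narrow decomposition in the manner of Bourgain and Guth \cite{BG}, applied to the normals.

\begin{proposition}[Strichartz estimate for layers]\label{layer}
There is $c=c(n)>0$ with the following property. There are weights $w_j\geq0$, $j\in\mathcal J$, depending only on $\Omega$ and $\delta$, such that $\sum_{j\in\mathcal J}w_j\lesssim\delta^{1+c}$ and
\[
\avg(\theta^*_a)^p\,dX\lesssim\mathcal A^p\sum_{j\in J}w_j
\]
for every layer $a$ on a set $J\subset\mathcal J$.
\end{proposition}

\begin{proof}
If $\delta$ is bounded below, take $w_j=1$ and use \eqref{upper}. Assume now that $\delta$ is small.

Partition the unit sphere into $O(r^{-d})$ sets $S_i$, $i\geq1$, of diameter at most $r$, each within distance $r$ of only $O(1)$ others. Let $J_0=J\cap\mathcal J_0$, and let $J_i$ consist of the regular $j\in J$ with $\nu_{b_j}\in S_i$. Split $a=a_0+\sum_{i\geq1}a_i$ accordingly. At each point $(X,y)$, compare the terms with the largest of the $|\theta_{a_i}|$, $i\geq1$. This gives
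\[
|\theta_a|\lesssim|\theta_{a_0}|+\max_{i\geq1}|\theta_{a_i}|+r^{-d}\max_{\operatorname{dist}(S_i,S_{i'})\geq r}|\theta_{a_i}\theta_{a_{i'}}|^{1/2}.
\]

By \eqref{g1} and \eqref{g2}, each $a_i$ with $i\geq1$ is supported in a box with one side $\asymp rM$ and the other sides $\asymp M$. Proposition \ref{moments}(i) therefore applies to it with $|\Pi|/M^n\lesssim r$. For a separated pair, Proposition \ref{moments}(ii) and H\"older's inequality give
\[
\avg\sup_y|\theta_{a_i}\theta_{a_{i'}}|^{p/2}\,dX\lesssim\big(\delta^{7/4}\beta(J)^2\big)^{\frac{n+1}{n+2}}\mathcal A^p\lesssim\delta^{5/4}\beta(J)\mathcal A^p,
\]
since $\frac{n+1}{n+2}\geq\frac34$. Replacing the maxima of $p$-th powers by sums, we obtain
\[
\avg(\theta_a^*)^p\,dX\lesssim\mathcal A^p\Big(\delta^{1-\epsilon}\beta(J_0)+\delta^{1-\epsilon}r\beta(J)+r^{-d(p+2)}\delta^{5/4}\beta(J)\Big).
\]

Take $\gamma$ so small that $r^{-d(p+2)}\delta^{1/4}\leq r$, and let $\epsilon=c=\gamma/2$. The estimate then holds with $w_j=\delta^{d+1-c}$ for singular $j$ and $w_j=\delta^{d+1+c}$ for regular $j$. By \eqref{sing}, the total weight is $O(\delta^{1+c})$.
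\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $t\leq1$ the sums are bounded. By summing a geometric series, it suffices to treat the supremum over $M\leq t\leq2M$, with $M$ a power of $2$.

Let $\phi$ be smooth, supported in the unit ball and of integral $1$. Put $\phi_H=H^{-n}\phi(\cdot/H)$, and decompose
\[
\mathbf 1_{t\Omega}=\mathbf 1_{t\Omega}*\phi_M+\sum_{H=1,2,4,\dots,M/2}a_{t,H}+g_t,
\]
where
\[
a_{t,H}=\mathbf 1_{t\Omega}*(\phi_H-\phi_{2H}),\qquad g_t=\mathbf 1_{t\Omega}-\mathbf 1_{t\Omega}*\phi_1.
\]
By \eqref{upper}, the first term contributes $O(M^{n/2}\alpha_M(X)^{1/2})$, uniformly in $t$. This satisfies the required estimate by \eqref{tail}.

Let $Y$ denote either $M^{-n/2}\sup_t\theta^*_{a_{t,H}}$ or $M^{-n/2}\sup_t\theta^*_{g_t}$. In the second case take $H=1$. With $\delta=H/M$, we claim that
\begin{equation}\label{local}
\avg Y^p\,dX\lesssim\delta^{c/2}\alpha_0^{p/2},\qquad\sup_BY\lesssim\delta^{-n}\alpha_0^{1/2}
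\end{equation}
for every cube $B$ of side $H^{-2}$.

In the first case we use the formula
\[
a_{t,H}(x)=t^n\int_\Omega(\phi_H-\phi_{2H})(x-t\xi)\,d\xi.
\]
It shows that the $x$-derivatives of order $N$ of $a_{t,H}$ and $H\partial_ta_{t,H}$ are $O_N(H^{-N})$. Both functions vanish outside the $2H$-neighbourhood of $t\partial\Omega$. By a partition of unity they are layers, with $t$ in place of $M$. The second bound in \eqref{local} follows from \eqref{upper} and the triangle inequality. For the first, we have
\[
\sup_t(\theta^*_{a_{t,H}})^p\lesssim\frac1H\int_M^{2M}\Big((\theta^*_{a_{t,H}})^p+(\theta^*_{H\partial_ta_{t,H}})^p\Big)dt.
\]
By Proposition \ref{layer}, the average of this over $B$ is $O(\delta^{-1}\delta^{1+c}\mathcal A^p)$, as needed.

For $g_t$, the second bound in \eqref{local} follows by counting lattice points. To prove the first, fix an integer $N\in[M,2M)$ and let $t\in[N,N+1]$. Let $\mathcal J_N$ be the set $\mathcal J$ for $\delta=1/N$. Every bounded sequence supported on $\mathcal J_N$ is the restriction to $\Z^n$ of a layer with $H=1$: take the $f_j$ to be multiples of a bump function vanishing on $\Z^n\setminus\{0\}$. Write
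\[
g_t=g_N-\int_N^t\partial_s(\mathbf 1_{s\Omega}*\phi_1)\,ds+(\mathbf 1_{t\Omega}-\mathbf 1_{N\Omega}).
\]
On $\Z^n$, both $g_N$ and the integrand are bounded and supported on $\mathcal J_N$. Proposition \ref{layer} therefore controls the first two terms, including the supremum over $t$.

On $\Z^n$ the last term equals $\mathbf 1_{E_t\setminus N\Omega}-\mathbf 1_{E_t\setminus t\Omega}$, where
\[
E_t=\Z^n\cap\bigcup_{N\leq s\leq t}s\Omega.
\]
Both sets are contained in $\mathcal J_N$. Both increase with $t$, because $\{s>0:m\in s\Omega\}$ is an interval for each $m$.

An increasing family of subsets of $\mathcal J_N$ consists of initial segments for some ordering. As in the Rademacher--Menshov argument, each initial segment is a disjoint union of $O(\log2M)$ dyadic blocks, and each index belongs to $O(\log2M)$ blocks. Apply H\"older's inequality and then Proposition \ref{layer} to every block. Adding the weights gives
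\[
\avg\sup_{N\leq t\leq N+1}(\theta^*_{g_t})^p\,dX\lesssim(\log2M)^pM^{-1-c}\mathcal A^p.
\]
Summing over $N$ completes the proof of \eqref{local}.

It remains to pass to a weak-type bound. Tile $\T$ by cubes of side $H^{-2}$. By \eqref{temp} and \eqref{tail}, the cubes with $\alpha_0\geq V$ have total measure $O(V^{-p/2})$. Fix $\lambda>0$.

The cubes with $\alpha_0\geq\lambda^2\delta^{-c/p}$ have total measure $O(\lambda^{-p}\delta^{c/2})$. The cubes with $\alpha_0\leq c'\lambda^2\delta^{2n}$ do not meet $\{Y>\lambda\}$ if $c'$ is small. The others fall into $O(\log(2/\delta))$ classes $V\leq\alpha_0<2V$. By Chebyshev's inequality and \eqref{local}, each class contributes
\[
\lesssim V^{-p/2}\cdot\lambda^{-p}\delta^{c/2}V^{p/2}
\]
to the measure of $\{Y>\lambda\}$. Therefore
\[
\|Y\|_{L^{p,\infty}(\T)}\lesssim\big(\delta^{c/2}\log(2/\delta)\big)^{1/p}.
\]
These bounds are summable over dyadic $\delta$, which proves the theorem.
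\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The lattice points of a box $R\in\mathcal R_M$ are those of a product $\prod_i[u_i,v_i)$ with integer endpoints and $0\leq v_i-u_i\leq2M$. Choose $\chi\in C_c^\infty(-1,3)$ equal to $1$ on $[0,2]$. Then
\[
\mathbf 1_{[u_i,v_i)}=\chi\big((\cdot-u_i)/M\big)\big(\mathbf 1_{u_i+[0,3M]}-\mathbf 1_{v_i+[0,3M]}\big).
\]
Multiply these identities and use \eqref{mult} and \eqref{shift}. This gives
\begin{equation}\label{boxes}
\sup_{R\in\mathcal R_M}\theta^*_R\leq(2\|\widehat\chi\|_1)^n\,\theta^*_{[0,3M]^n}.
\end{equation}
Now apply Theorem \ref{thm1} to the unit cube.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By periodicity we may assume $X\in\T$. For every $\epsilon>0$, Theorem \ref{thm1} gives
\[
\Big|\Big\{X\in\T:\sup_{t\leq e^{j+1}}\theta^*_{t\Omega}(X)>\epsilon e^{jn/2}\psi(j)\Big\}\Big|\lesssim\psi(j)^{-p}.
\]
If the series converges, the Borel--Cantelli lemma and the monotonicity of $\psi$ show that the upper limit is almost surely at most $\epsilon$. Hence it is almost surely zero. If the series diverges, apply \eqref{lower} with $H=e^j$ and the last assertion of Proposition \ref{volume}.

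The statement for boxes follows in the same way, using Corollary \ref{cor2} and the fact that $[0,M]^n\in\mathcal R_M$.
\end{proof}

\section{Concluding remarks}\label{sec4}

\subsection{The role of convexity}
Proposition \ref{moments}(i) uses only that $\partial\Omega$ is a finite union of Lipschitz graphs. Its gain $\delta^{1-\epsilon}$ is enough for a single dilation. The proof therefore also gives
\[
\|\theta^*_{M\Omega}\|_{L^{2n+2,\infty}(\T)}\lesssim M^{n/2}
\]
for every bounded Lipschitz domain.

The supremum over dilations costs $\delta^{-1}$ and uses up that gain. Convexity supplies the extra power. Regular boundary points with close normals lie in a thin slab. Those with separated normals are joined by a chord transversal to the boundary, and this makes the moment of order $2n+4$ available.

\subsection{Sharpness of the results}
The power $M^{n/2}$ in Theorem \ref{thm1} is forced by \eqref{lower}. For large $M$ we also have $|\theta_{M\Omega}(X,0)|\asymp M^n$ whenever $\|X\|\leq c'M^{-2}$, with $c'$ small. These matrices form a subset of $\T$ of measure $\asymp M^{-n(n+1)}$, so the estimate fails in $L^{s,\infty}$ for every $s>2n+2$.

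The convergence half of Theorem \ref{thm3} holds simultaneously for all linear terms. The divergence half concerns the supremum over $y$; we do not claim it for a prescribed $y$.

\end{document}
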